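\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsthm,amsmath,tikz-cd}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\G}{\mathbb G}\newcommand{\PP}{\mathbb P}
\newcommand{\Oc}{\mathcal O}\newcommand{\Ic}{\mathcal I}\newcommand{\Gc}{\mathcal G}
\newcommand{\Xc}{\mathcal X}\newcommand{\Fc}{\mathcal F}\newcommand{\Pc}{\mathcal P}
\newcommand{\Hc}{\mathcal H}\newcommand{\La}{\check\Lambda}\newcommand{\bv}{\mathbf v}
\newcommand{\bmu}{\boldsymbol\mu}\newcommand{\CC}{\mathbf C}\newcommand{\an}{\mathrm{an}}
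\DeclareMathOperator{\Aff}{Aff}\DeclareMathOperator{\Sk}{Sk}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\res}{res}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\trop}{trop}\DeclareMathOperator{\cl}{cl}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\chr}{char}\DeclareMathOperator{\dlog}{dlog}

\title[Non-archimedean periods in every characteristic]{Non-archimedean periods for log Calabi-Yau varieties in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We construct the $K$-affine structure of Kontsevich and Soibelman in arbitrary residue characteristic and prove an arithmetic form of their period conjecture in every dimension. Over a local field, the non-archimedean periods of a log Calabi-Yau variety are Kummer classes of its middle cohomology, including at the residue characteristic $p$. In mixed characteristic the results are exact for fibrations which come from a Calabi-Yau model, and hold up to $p$-power roots of unity in general. For log Calabi-Yau surfaces, we extend the theorem of Karwa and Lai to every complete non-archimedean field and remove its hypothesis on the reduction.
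\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}

Let $K$ be a field which is complete for a non-trivial non-archimedean absolute value. Write $R$ for its valuation ring, $k$ for its residue field and $p$ for the characteristic exponent of $k$. A \textit{log Calabi-Yau pair} is a smooth, projective, geometrically connected $K$-variety $X$ of dimension $n\geq1$ with a reduced, possibly empty, divisor $D\in|-K_X|$. If $\chr K>0$, we also require $H^1(X,\Oc_X)=0$. Put $U=X\setminus D$ and let $\Omega$ generate $\omega_X(D)$.

By a \textit{torus fibration on $U$} we mean an affinoid torus fibration $\rho:W\to B$ from an open subset $W\subseteq U^\an$ onto a connected $n$-manifold, on which $\Omega$ has constant norm (\S\ref{affinoid}). The main example is the smooth part of a non-archimedean SYZ fibration. Let $\La$ be the sheaf of integral cotangent vectors on $B$. When $\chr k=0$, Kontsevich and Soibelman \cite{KS} use the multiplicative residue
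\begin{equation}\label{ksres}
\res(1+g)=\exp\frac{\Res(\Omega\log(1+g))}{\Res\Omega},\qquad |g|<1,
\end{equation}
to define an extension $\Aff_K$ of $\La$ by $K^\times$, the \textit{$K$-affine structure}. Pairing with its class gives the \textit{non-archimedean period map}
\[
\Pc^\an:H_1(B,\La)\longrightarrow K^\times .
\]
Their Conjecture 10 predicts that, for a degenerating complex family, $\Pc^\an$ computes exponentials of period integrals.

Karwa and Lai \cite{KL} proved this for a class of \textit{Looijenga pairs} $(Y,D)$, that is, geometrically rational surfaces with a singular nodal anticanonical curve. The periods of such a pair are given by the restriction map
\[
\Pc:D^\perp=\{L\in\Pic(Y):L\cdot D_i=0\text{ for all components }D_i\}\longrightarrow\Pic^0(D)\cong K^\times .
\]
They show that $\Pc^\an=\Pc$ when $K=\C((t))$ and the pair reduces to a Looijenga pair of the same combinatorial type.

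We remove the restrictions on the field and on the reduction, and we prove a comparison in all dimensions over local fields. The first difficulty is that \eqref{ksres} is meaningless in characteristic $p$, and can diverge in mixed characteristic (Example \ref{diverge}).

\begin{thm}\label{thmA}
A torus fibration $\rho$ on $U$ has a canonical $K$-affine structure, equal to that of Kontsevich and Soibelman when $\chr k=0$, in each of the following cases:
\begin{enumerate}
\item $\chr K=\chr k$;
\item $\rho$ comes from a Calabi-Yau model (Definition \ref{modeldef});
\item $(X,D)$ is a Looijenga pair with a toric model.
\end{enumerate}
In the remaining cases the same holds with $K^\times\otimes\Z[1/p]$ in place of $K^\times$.
\end{thm}

Case (2) includes the fibrations defined by Kulikov models and by minimal dlt models with reduced special fibre. As for (3), every Looijenga pair has a toric model after a finite extension of $K$ and blowups of nodes of $D$. The same reduction is made in \cite{KL}.

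\begin{thm}\label{thmB}
Let $(Y,D)$ be a Looijenga pair with a toric model over any $K$, and let $U=Y\setminus D$.
\begin{enumerate}
\item There is a retraction $U^\an\to\Sk(U)$ which is a torus fibration over the complement $\iota:B\hookrightarrow\Sk(U)$ of finitely many focus-focus points, and a commutative diagram
\[
\begin{tikzcd}[row sep=small]
H_1(\Sk(U),\iota_*\La)\ar[rr,"\Pc^\an"]\ar[rd,"\sim"']&&K^\times\\
&D^\perp\ar[ru,"\Pc"']&
\end{tikzcd}
\]
\item The resulting $K$-affine structure on $\Sk(U)$ determines $U$ up to isomorphism over $K$.
\item For every torus fibration on $U$, there is a natural homomorphism $\beta\mapsto L_\beta$ from $H_1(B,\La)$ to $D^\perp$ with $\Pc(L_\beta)=\Pc^\an(\beta)$.
\end{enumerate}
\end{thm}

Now let $K$ be a local field, with absolute Galois group $G_K$, and let $n$ be arbitrary. Fix a prime $\ell\neq\chr K$ and let $H_\ell$ be $H^n_c(U_{\overline K},\Z_\ell(1))$ modulo torsion. Up to a Tate twist, this is the \'etale counterpart of the middle homology of $U$. A fibre of $\rho$ defines a non-torsion \textit{vanishing class} $\gamma_0$, and hence a submodule $\Z_\ell(1)\gamma_0\subseteq H_\ell$. The \textit{$\ell$-adic period map} is the connecting homomorphism
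\[
\Pc_\ell:\big(H_\ell/\Z_\ell(1)\gamma_0\big)^{G_K}\longrightarrow H^1(K,\Z_\ell(1))=\varprojlim_m K^\times/(K^\times)^{\ell^m}.
\]
For a Tate curve it returns the Tate parameter. Our main result is the following.

\begin{thm}\label{thmC}
Let $\rho$ be a torus fibration on a log Calabi-Yau variety over a local field $K$, and let $\ell\neq\chr K$. Suppose that $\ell\neq p$ or that $\rho$ comes from a Calabi-Yau model. Then there is a canonical cycle class map $\cl_\ell$, and the diagram
\[
\begin{tikzcd}
H_1(B,\La)\ar[r,"\Pc^\an"]\ar[d,"\cl_\ell"']&K^\times\ar[d]\\
\big(H_\ell/\Z_\ell(1)\gamma_0\big)^{G_K}\ar[r,"\Pc_\ell"]&\varprojlim K^\times/(K^\times)^{\ell^m}
\end{tikzcd}
\]
commutes. For $\ell=p$ and arbitrary $\rho$, the same holds after tensoring with $\Q$.
\end{thm}

Here $K^\times$ is read as $K^\times\otimes\Z[1/p]$ in the last case of Theorem \ref{thmA}. Theorem \ref{flat} treats $\ell=\chr K$ for proper varieties, using flat cohomology. Since $K^\times$ embeds in the product of its $\ell$-adic completions, these statements together characterise $\Pc^\an$. They also show that the extension classes at the various primes come from a single element.

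For K3 surfaces the periods account for the whole Galois representation.

\begin{cor}\label{corK3}
Let $X$ be a K3 surface over a finite extension $K$ of $\Q_p$, with a torus fibration over the complement of $24$ focus-focus points in $S^2$. For every prime $\ell$, the map $\cl_\ell$ induces an isomorphism
\[
H_1(S^2,\iota_*\La)\otimes\Q_\ell\cong\gamma_0^\perp/\Q_\ell(1)\gamma_0 .
\]
The $K$-affine structure determines the $G_K$-representation $H^2(X_{\overline K},\Q_\ell(1))$.
\end{cor}

We leave two questions open. We do not know whether inverting $p$ is necessary in mixed characteristic when no model is given. For $n\geq3$ we do not determine the image of $\cl_\ell$. We also do not treat complex period integrals beyond the case of Looijenga pairs.

\subsection{Motivation}

The parameter $q$ of a Tate curve is the monodromy of the $K$-affine structure around its skeleton. It is an exponentiated period integral for a complex family, and it is the extension class of the Tate module over a local field. The conjecture of Kontsevich and Soibelman generalises the first of these facts, and Theorem \ref{thmC} generalises the second.

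The idea of the proof is that the residue is a global operation. A unit $f$ with $|f-1|<1$ near one fibre of $\rho$ can be multiplied by $\gamma_0$ to give a class in $H^n(X^\an,\Oc^\times)$. We show that this class is also represented by a constant, which is $\res(f)$. This description needs no exponential, and it leads directly to the Kummer sequence.

\subsection{Relations to other works}

The closest earlier result is that of Karwa and Lai \cite{KL}. By \cite[Proposition 3.12]{Fr}, the map $\Pc$ computes period integrals for complex pairs. So Theorem \ref{thmB} also gives their case of the complex conjecture without any assumption on the reduction. They construct their fibration by blowups and flops of a model. Ours is given by a formula, adapted from the local model in \cite[\S8]{KS}; order statistics are used for a similar purpose by Yuan \cite{Yu}. Our computation of $\Pc$ follows Gross, Hacking and Keel \cite{GHK2}, who prove the Torelli theorem over $\C$.

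Nicaise, Xu and Yu \cite{NXY} construct SYZ fibrations from minimal models in residue characteristic zero. Ruddat and Siebert \cite{RS} compute complex periods of toric degenerations over tropical cycles. Kontsevich and Soibelman briefly discuss positive residue characteristic for the K3 surfaces which they construct.

On the arithmetic side, Berkovich \cite{Be00} identifies the weight zero part of \'etale cohomology with the topological cohomology of the analytification. Theorem \ref{thmC} concerns the next step of the weight filtration. Raskind and Xarles \cite{RX} define periods of totally degenerate $p$-adic varieties as Kummer classes, much as $\Pc_\ell$ is defined above. Stienstra \cite{St} and Vologodsky \cite{Vo} study canonical coordinates of Calabi-Yau families by crystalline methods, and the latter compares them with complex ones through a $1$-motive. Our definition of the residue is based on the formal group of Artin and Mazur \cite{AM}.

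\subsection{Outline}
In \S\ref{prelim} we introduce the vanishing class and prove an approximation lemma. In \S\ref{logcy} we construct the fibration on a log Calabi-Yau surface, and in \S\ref{tropical} we compute its tropical cycles. Theorem \ref{thmA} is proved in \S\ref{Kaff}, and the comparison theorems in \S\ref{period}.

\section{Preliminaries}\label{prelim}

We write $\val=-\log|\cdot|$, and $\CC$ for the completion of $\overline K$.

\subsection{Affinoid torus fibrations}\label{affinoid}

The base $B$ is covered by \textit{charts}. These are open sets $V$, identified with convex open subsets of $\R^n$, over which $\rho$ is isomorphic to $\trop=(\val z_1,\dots,\val z_n):\G_m^{n,\an}\to\R^n$. Put $W_V=\rho^{-1}(V)$. Every unit on $W_V$ has the form $az^m(1+g)$ with $a\in K^\times$ and $|g|<1$ everywhere \cite[\S4.1]{KS}. Let $\Oc^1$ be the sheaf of units $1+g$ with $|g|<1$. Omitting $\rho_*$ from the notation, we have an exact sequence on $B$:
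\begin{equation}\label{units}
1\longrightarrow K^\times\Oc^1\longrightarrow\Oc^\times\longrightarrow\La\longrightarrow0 .
\end{equation}
Multiplying the $z_i$ by sections of $\Oc^1$ gives another coordinate system. A non-zero analytic function on $W_V$ is a unit over a dense open subset of $V$, namely where one of its monomials dominates.

The residue of a form $\varphi\,\dlog z_1\wedge\dots\wedge\dlog z_n$ is the constant term of $\varphi$. In characteristic zero, the forms of residue zero are the exact ones, and the residue depends on the coordinates only through the orientation. The \textit{constant norm} assumption is that $|\varphi|$ is constant for the form $\Omega$. It means that the constant term dominates, so $\Res\Omega\neq0$.

\subsection{The vanishing class}\label{vanishing}

Let $\Ic=\Oc_X(-D)\cong\omega_X$. Then $H^n(X,\Ic)$ is a line, and $H^{n-1}(X,\Ic)=0$ if $\chr K>0$. On $X^\an$ put
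\[
\Gc=\ker(\Oc_X^\times\to\Oc_D^\times),\qquad\Gc^1=\Gc\cap\Oc^1 .
\]
Cohomology of $X^\an$ is taken in the rigid topology. It is computed by \v Cech cochains on finite affinoid coverings and vanishes above degree $n$ \cite[\S2.5]{dJvdP}. We refine coverings without comment and write $\delta$ for the coboundary.

Since $\rho$ is proper, compactly supported cochains on $B$ pull back to $X^\an$. This gives maps $H^i_c(B,\rho_*\Fc)\to H^i(X^\an,\Fc)$. Let $V$ be an oriented chart and $e$ an integer cocycle representing the generator of $H^n_c(V,\Z)$. The \textit{vanishing class} $\gamma_0$ is the class of $e$ in $H^n_c(U^\an,\Z)$. For $f\in\Fc(W_V)$, we write
\[
\langle f\rangle\in H^n(X^\an,\Fc)
\]
for the class of $fe$, or of $f^e$ in multiplicative notation. It does not change when $V$ shrinks.

There is a convenient choice of $e$. Suppose that $n+1$ members of a covering intersect in a fibre $\rho^{-1}(b)$ which meets no other member. Suppose also that, near this fibre, they are the preimages of the maximal cones of a complete simplicial fan centred at $b$. Then we may take $e$ to be $\pm1$ on this intersection and $0$ elsewhere. We call it the \textit{point cocycle}.

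\begin{eg}\label{Pn}
Let $X=\PP^n$ with its toric boundary, let $\rho=\trop$, and take $b\in\val(\overline K^\times)^n$. The fan centred at $b$ gives a covering by $n+1$ polydiscs. An $n$-cochain of $\Ic$ is a Laurent series $g$ on $\rho^{-1}(b)$. On the intersection omitting the $j$-th polydisc, the sections of $\Ic$ are the series whose monomials have positive exponent in the $j$-th homogeneous coordinate. Every non-constant monomial has some positive exponent. Hence
\[
g=g_0e+\delta h,\qquad\|h\|\leq\|g\|,
\]
where $g_0$ is the constant term. Coboundaries have no constant term, so $\langle1\rangle\neq0$. For the same reason, $(1+az^m)^e$ is a multiplicative coboundary when $m\neq0$ and $|az^m|<1$ over $b$.
\end{eg}

\begin{lem}\label{nonzero}
For every torus fibration, $\langle1\rangle$ spans $H^n(X,\Ic)$. If $\chr K=0$, then $\langle g\rangle=\frac{\Res(g\Omega)}{\Res\Omega}\langle1\rangle$ for all $g\in\Oc(W_V)$.
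\end{lem}

\begin{proof}
The Gauss point of a fibre lies over the generic point of $X$, so $K(X)$ is dense in its completed residue field. Choose $w_i\in K(X)$ with $|w_i/z_i-1|<1$ at this point. Near the fibre, $w_i/z_i-1$ is a quotient of Laurent series. We may therefore replace $V$ by a smaller chart on which $w_i/z_i\in\Oc^1$. The $w_i$ are then coordinates.

Write $w_i=\sigma_i/\sigma_0$, where the $\sigma_i$ are sections of a very ample line bundle. Shrink $V$ so that its closure is compact in the previous chart and $\sigma_0$ has no zero over it. Tuples of $n+1$ sections without a common zero are dense. After a small perturbation we thus obtain a finite morphism $\phi:X\to\PP^n$ which maps $W_V$ isomorphically onto $\trop^{-1}(V)$.

It follows that $W_V$ is open and closed in $\phi^{-1}(\trop^{-1}V)$. The trace $\phi_*\omega_X\to\omega_{\PP^n}$ therefore sends $\langle g\Omega\rangle$ to the class of the same form on $\PP^n$. By Example \ref{Pn}, this is $\Res(g\Omega)$ times a generator. Both claims follow, since $\Res\Omega\neq0$.
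\end{proof}

\subsection{Models}

\begin{defn}\label{modeldef}
Let $\Xc$ be a proper flat $R$-model of $X$, and extend $\Ic$ to the ideal of the closure of $D$. We call $\Xc$ a \textit{Calabi-Yau model} if it has an open subset $\Xc^\circ$ such that:
\begin{enumerate}
\item $\Xc^\circ_k$ is geometrically reduced and geometrically connected, and its complement in $\Xc_k$ has codimension at least $2$;
\item $\Xc^\circ$ is Gorenstein over $R$, and $\omega_{\Xc^\circ/R}\cong\Ic|_{\Xc^\circ}$.
\end{enumerate}
A \textit{deepest point} is a point $x\in\Xc^\circ(k)$, off the closure of $D$, which is sent to the origin by an \'etale map from a neighbourhood to
\[
\Spec R[z_0,\dots,z_n]/(z_0\cdots z_n-\pi),\qquad0<|\pi|<1 .
\]
The tube of $x$ is fibred by $(\val z_i)_i$ over an open simplex. We say that $\rho$ \textit{comes from} $\Xc$ if, locally on a dense open subset of $B$, it is the restriction of such a fibration to an open subset of the simplex.
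\end{defn}

\subsection{Successive approximation}

Fix a finite affinoid covering of $X^\an$. Give the algebras of its intersections submultiplicative Banach norms for which restriction is contractive; by default these are the supremum norms. Let $C^\bullet$ be the \v Cech complex of $\Ic$. Let $C^\bullet\langle s\rangle$ denote restricted power series in variables $s=(s_1,\dots,s_r)$, with the Gauss norm. A \textit{small family} is an element $u$ of $1+C^i\langle s\rangle$, or of $K\langle s\rangle$, with $u(0)=1$ and $\|u-1\|<1$.

\begin{lem}\label{newton}
Let $e\in C^i$ be an integer cocycle and let $c\geq1$. Suppose that for all $0<\epsilon<1$ and all $g\in C^i$ with $\|g\|\leq\epsilon$ and $\|\delta g\|\leq\epsilon^2$, there are $a\in K$ and $h\in C^{i-1}$ with
\[
|a|\leq c\epsilon,\qquad\|h\|\leq c\epsilon,\qquad\|g-ae-\delta h\|\leq c\epsilon^2 .
\]
Then every small family $u$ of multiplicative $i$-cocycles with $\|u-1\|<c^{-2}$ can be written as $a^e\delta h$ for small families $a$ and $h$. If $e$ spans $H^i(X,\Ic)$, the hypothesis holds for some $c$.
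\end{lem}

\begin{proof}
Write $u=1+g$ with $\|g\|\leq\epsilon<c^{-2}$. The cocycle condition gives $\|\delta g\|\leq\epsilon^2$. Apply the hypothesis to the finitely many coefficients of $g$ of norm greater than $\epsilon^2$. This gives polynomials $a$ and $h$ in $s$, without constant term, such that
\[
\big\|u\,(1+a)^{-e}\,\delta(1+h)^{-1}-1\big\|\leq c^2\epsilon^2 .
\]
Since $c^2\epsilon<1$, the iteration converges, and so do the products of the corrections.

The cohomology of $C^\bullet$ is finite dimensional by GAGA, so $\delta$ has closed range. The last claim follows from the open mapping theorem, applied to $C^i\to\delta C^i$ and to $K\oplus C^{i-1}\to\ker\delta$.
\end{proof}

\section{Log Calabi-Yau surfaces}\label{logcy}

\subsection{Algebraic periods}\label{algper}

A \textit{toric model} presents $(Y,D)$ as an iterated blowup of a smooth projective toric pair $(\overline Y,\overline D)$ at $K$-rational smooth points of the boundary, with $D$ the strict transform of $\overline D$. One exists after a finite extension and blowups of nodes \cite[Proposition 1.3]{GHK1}. The proof uses only minimal rational surfaces and elementary transformations, so it is valid in every characteristic. Blowing up nodes changes none of $U$, $D^\perp$ and $\Pc$. We do so freely, and assume that the fan of $\overline Y$ refines the fan of $\PP^2$.

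Let $T\subset\overline Y$ be the torus, with cocharacter lattice $\Z^2$ and character lattice $M$. Index the blowups by $j=1,\dots,Q$. The $j$-th centre lies on the divisor of a primitive vector $\bv_j\in\Z^2$. Put $m_j=\det(\bv_j,\cdot)\in M$ and $x_j=z^{m_j}$. The centre is the point $P_j$ where $x_j=-\mu_j$, for some $\mu_j\in K^\times$. We impose no condition on the $\mu_j$, and centres may be repeated. Let $E_j\in\Pic(Y)$ be the total transform of the $j$-th exceptional curve.

Orient $D$ so that $\Pic^0(D)\cong K^\times$ sends $\Oc_D(P-P')$ to $x(P)/x(P')$, whenever $P,P'$ are smooth points on the divisor of $\bv$ and $x=z^{\det(\bv,\cdot)}$.

\begin{lem}\label{Dperp}
There is an isomorphism $d\mapsto L_d$ from $\{d\in\Z^Q:\sum d_j\bv_j=0\}$ to $D^\perp$, and $\Pc(L_d)=\prod_j\mu_j^{-d_j}$.
\end{lem}

\begin{proof}
Taking degrees on the boundary divisors identifies $\Pic(\overline Y)$ with the group of integer relations among the primitive ray generators. Let $\overline L$ correspond to the relation $\sum d_j\bv_j=0$, and put $L_d=\overline L-\sum d_jE_j$. These are exactly the classes orthogonal to all components of $D$.

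On each boundary divisor let $o$ be the point $x=-1$. The restriction of any $\overline L$ to $\overline D$ is represented by a divisor supported at these points \cite[Lemma 2.8]{GHK2}. We recall the argument, which works in any characteristic. We may assume $\overline L$ is ample. Placing binomial coefficients along the edges of its polygon then gives a section which restricts to a power of $1+x$ on each divisor.

Thus $L_d|_D=\Oc_D(\sum d_j(o_j-P_j))$, and the formula follows.
\end{proof}

\subsection{Construction of the fibration}\label{fibration}

We identify $\Sk(U)$ with the skeleton $\R^2$ of $T$. First consider a single ray $\bv$, and number the blowups on its divisor $1,\dots,t$. Let $x$ be as above, and let $y_0$ be a monomial of degree $1$ on $\bv$. Put $y_j=y_{j-1}/(x+\mu_j)$.

Let $U_\bv\subseteq U$ be the union of $T$ and the part of $U$ lying over this divisor. The standard charts of a blowup show that each $y_j$ is a morphism $U_\bv\to\PP^1$, and that $U_\bv$ is covered by the surfaces
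\[
U_j=\{y_{j-1}\neq\infty,\ y_j\neq0\}=\Spec K[x^{\pm1},y_{j-1},y_j']/(y_{j-1}y_j'-x-\mu_j),
\]
where $y_j'=1/y_j$. The locus $T_j$ where $y_j\neq0,\infty$ is a torus with coordinates $(x,y_j)$, and $\Omega$ is a multiple of $\dlog x\wedge\dlog y_j$.

On $U_\bv^\an$ define
\[
\xi=\val x,\qquad\eta_j=\val y_j+\sum_{i\leq j}\min(\xi,\val\mu_i)\in[-\infty,\infty].
\]
By the ultrametric inequality, $\eta_{j-1}\geq\eta_j$, with equality unless $\xi=\val\mu_j$. Also $\eta_0>-\infty$ and $\eta_t<\infty$. Choose real numbers $r_1<\dots<r_t$ and put
\[
\eta=\operatorname{median}(\eta_0,\dots,\eta_t,r_1,\dots,r_t),\qquad\rho_\bv=(\xi,\eta):U_\bv^\an\longrightarrow\R^2 .
\]
Here $\R^2$ has the coordinates dual to $(x,y_0)$. Let $b_j=(\val\mu_j,r_j)$. For $0\leq j\leq t$, let $O_j$ be the complement of the half-lines $b_i-\R_{\geq0}\bv$ for $i\leq j$ and $b_i+\R_{\geq0}\bv$ for $i>j$. These open sets cover $\R^2\setminus\{b_1,\dots,b_t\}$.

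\begin{lem}\label{charts}
The maps $\rho_\bv$ and $(\xi,\eta_j)$ have the same preimage of $O_j$, and agree on it. Hence $\rho_\bv$ is an affinoid torus fibration over $O_j$, with coordinates $(x,y_j)$.
\end{lem}

\begin{proof}
Fix $\xi$. Let $i\leq j<i'$ be the indices nearest to $j$ with $\val\mu_i=\val\mu_{i'}=\xi$. If there is no such index on one side, take $i=0$ and $r_0=-\infty$, or $i'=t+1$ and $r_{t+1}=\infty$. The slice of $O_j$ at $\xi$ is the interval $(r_i,r_{i'})$, and $\eta_i=\dots=\eta_{i'-1}=\eta_j$.

If $\eta_j$ lies in this interval, then $r_l\leq\eta_l\leq r_{l+1}$ for some $i\leq l<i'$, and the median is $\eta_l=\eta_j$. If $\eta_j\geq r_{i'}$, then the $t+1$ numbers $\eta_0,\dots,\eta_{i'-1},r_{i'},\dots,r_t$ are at least $r_{i'}$, and so is the median. The case $\eta_j\leq r_i$ is symmetric.

Finally, $(\xi,\eta_j)$ is the tropicalisation of $T_j$ followed by a piecewise linear homeomorphism.
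\end{proof}

Now do this for every ray, and return to the numbering $j=1,\dots,Q$. Put $H_j=b_j+\R_{\geq0}\bv_j$ and $Z_j=b_j+\R\bv_j$. The lines $Z_j$ do not depend on the $r_j$. We may therefore take the $r_j$ so large that
\begin{equation}\label{far}
H_j\cap Z_i=\emptyset\ \text{ if }\bv_i\neq\pm\bv_j,\qquad H_j\cap H_i=\emptyset\ \text{ if }\bv_i=-\bv_j .
\end{equation}
By Lemma \ref{charts}, each $\rho_\bv$ agrees with $\trop$ away from its own half-lines. So these maps glue to a continuous map $\rho:U^\an\to\R^2$, which is a torus fibration over $B=\R^2\setminus\{b_1,\dots,b_Q\}$. At a Gauss point of $T$ all the $\eta_j$ are equal, so $\rho$ is a retraction.

Near $b_j$, the function $x_j+\mu_j$ has slope $0$ on one side of $Z_j$ and slope $m_j$ on the other. We orient a small loop around $b_j$ so that the monodromy of $\La$ is
\begin{equation}\label{ff}
m\longmapsto m+\langle m,\bv_j\rangle m_j .
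\end{equation}
In particular, $b_j$ is a focus-focus point.

\section{Tropical geometry}\label{tropical}

A \textit{tropical cycle} is an element of $H_1(B,\La)$. If $B$ is oriented, Poincar\'e duality identifies this group with $H^{n-1}_c(B,\La)$. We fix its sign so that connecting homomorphisms to $H_0=H^n_c$ correspond.

Suppose that $B$ is the complement of finitely many focus-focus points in a surface $S$. We define $H_1(S,\iota_*\La)$ by cellular chains, with the singular points among the vertices, giving each cell the sections of $\iota_*\La$ over its closure as coefficients. An \textit{invariant loop} is a small loop around a singular point, carrying an invariant covector.

\begin{lem}\label{fill}
The group $H_1(S,\iota_*\La)$ is the quotient of $H_1(B,\La)$ by the invariant loops.
\end{lem}

\begin{proof}
Filling in a disc adds a vertex, an edge and a $2$-cell, each with the invariant covectors as coefficients. In the relative complex the edge cancels the vertex, and the $2$-cell bounds the invariant loop.
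\end{proof}

Return to the fibration of \S\ref{fibration}, and put $O=\R^2\setminus\bigcup H_j$. Choose disjoint paths in $O$ from a base point to the small loops around the $b_j$. Let $\lambda_j$ be the resulting based loops.

\begin{prop}\label{corr}
There is an isomorphism $H_1(\Sk(U),\iota_*\La)\to D^\perp$ sending a cycle $\sum\lambda_j\otimes a_j$, with $a_j\in M$, to $L_d$, where $d_j=\langle a_j,\bv_j\rangle$.
\end{prop}

\begin{proof}
The space $B$ retracts onto the wedge of the $\lambda_j$. By \eqref{ff}, the group $H_1(B,\La)$ consists of the tuples $(a_j)$ with $\sum d_jm_j=0$, or equivalently $\sum d_j\bv_j=0$. Every such $d$ occurs, because the $\bv_j$ are primitive. The tuples with $d=0$ are the sums of invariant loops. Now apply Lemmas \ref{Dperp} and \ref{fill}.
\end{proof}

\section{$K$-affine structures}\label{Kaff}

We begin by showing that Theorem \ref{thmA} cannot be proved locally.

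\begin{eg}\label{diverge}
In mixed characteristic, the form $\Omega=(1+z)\dlog z$ has constant norm on the annulus $|a|<|z|<1$. Formula \eqref{ksres} gives $\res(1+a/z)=\exp(a)$. This diverges if $|a|\geq|p|^{1/(p-1)}$.
\end{eg}

\subsection{The formal residue}

The next lemma says that the vanishing class identifies the Artin--Mazur group of $(X,D)$ with the formal multiplicative group.

\begin{lem}\label{AM}
Let $\mathfrak n$ be a finite dimensional nilpotent commutative $K$-algebra. Then $a\mapsto\langle a\rangle$ is an isomorphism $1+\mathfrak n\to H^n(X^\an,1+\mathfrak n\otimes\Ic)$.
\end{lem}

\begin{proof}
If $\mathfrak n^2=0$, this is Lemma \ref{nonzero}. In characteristic zero the logarithm reduces the general case to this one.

In positive characteristic, filter $\mathfrak n$ by its powers. The cohomology of $\Ic$ vanishes in degrees $n-1$ and $n+1$, so the same is true of every $1+\mathfrak n\otimes\Ic$. Both sides are therefore exact functors of $\mathfrak n$, and we conclude by induction.
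\end{proof}

Since $1+s$ has infinite order in $K[[s]]^\times$, the class $\gamma_0$ has infinite order, even after extending $K$ to $\CC$. In particular $H^n_c(B,\Z)\neq\Z/2$, so $B$ is orientable. We fix an orientation.

Let $V$ be a chart and let $g=(g_1,\dots,g_r)$ be functions on $W_V$. By Lemma \ref{AM}, there is a unique series $\Phi(g;s)\in K[[s_1,\dots,s_r]]$ with constant term $1$ such that
\[
\Big\langle1+\sum s_ig_i\Big\rangle=\big\langle\Phi(g;s)\big\rangle
\]
modulo every power of $(s_1,\dots,s_r)$. It is unchanged when $V$ shrinks. For a single variable $s$, uniqueness gives
\begin{equation}\label{ident}
\Phi(g;s)\Phi(g';s)=\Phi(g,g',gg';s,s,s^2),\qquad\Phi(g+g'+gg';s)=\Phi(g,g',gg';s,s,s),
\end{equation}
and $\Phi(a;s)=1+as$ for $a\in K$. If $\chr K=0$, Lemma \ref{nonzero} gives
\begin{equation}\label{expformula}
\Phi(g;s)=\exp\frac{\Res\big(\Omega\log(1+\sum s_ig_i)\big)}{\Res\Omega}.
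\end{equation}
We want to evaluate $\Phi$ at $s=1$.

\subsection{Convergence}

Suppose that $|g_i|<1$ on $W_V$, and put $F=1+\sum s_ig_i$. For an integer $m\geq1$, consider the equation
\begin{equation}\label{star}
F^{me}=a^e\,\delta h,\qquad a,h\text{ small families},
\end{equation}
for some covering and some cocycle $e$ as in \S\ref{vanishing}. Reducing modulo powers of $s$ shows that any solution has $a=\Phi(g;s)^m$. We call $\rho$ \textit{tight} if \eqref{star} can be solved with $m=1$ for all $V$ and $g$.

\begin{prop}\label{conv}
\begin{enumerate}
\item If $p>1$, then \eqref{star} can be solved with $m$ a power of $p$.
\item If $\rho$ comes from a Calabi-Yau model, it is tight.
\item Every torus fibration on a pair $(Y,D)$ as in \S\ref{algper} is tight.
\end{enumerate}
\end{prop}

\begin{proof}
(1) On the compact support of $e$ we have $\|F^{p^j}-1\|\to0$. Apply Lemmas \ref{nonzero} and \ref{newton}.

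(2) We will find a covering for which Lemma \ref{newton} applies with every $c>1$.

\textit{Step 1: a toric component.} Shrink $V$ to an open subset of the simplex of a deepest point $x$. Choose $b\in V$ whose barycentric coordinates have a common denominator $d$ prime to $p$. Some field factor $K'$ of $K[\varpi]/(\varpi^d-\pi)$ has degree prime to $p$ over $K$. Let $R'$ and $k'$ be its valuation ring and residue field.

Over $R'$, a neighbourhood of $x$ is \'etale over the toric scheme $z_0\cdots z_n=\varpi^d$, and $b$ is an interior lattice point of its simplex. The star subdivision at $b$ defines a proper modification $\Xc'\to\Xc_{R'}$ which is an isomorphism away from $x$. The new ray is generated at height one, so the toric modification is Gorenstein and crepant, with reduced special fibre. The fibre over $x$ is a complete toric variety $E$, whose fan has $n+1$ rays. It is a component of the special fibre $X_0$ of $\Xc'$. Hence $\Xc'$ is again a Calabi-Yau model.

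Cover $E$ by the $n+1$ toric charts over a small affine neighbourhood of $x$. Add affine open sets covering $\Xc_k\setminus\{x\}$. Completing and taking generic fibres gives an affinoid covering of $X^\an_{K'}$. It is defined over $K$, because the toric charts are cut out by rational inequalities among the $\val z_i$. The $n+1$ charts meet in $\rho^{-1}(b)$, and we let $e$ be the point cocycle.

\textit{Step 2: the class $e$ spans $H^n(X_0,\Ic_0)$}, where $\Ic_0=\Ic\otimes k'$. By Serre duality in top degree, the dual of this space is $\Hom(\Ic_0,\omega_{X_0})$. The sheaf $\omega_{X_0}$ has no embedded points, so this group embeds in the corresponding group on $X_0^\circ$, which is $H^0(X_0^\circ,\Oc)$. A function on $X_0^\circ$ extends to the normalisation of each component of $X_0$, so it is constant. Thus a non-zero map $\Ic_0\to\omega_{X_0}$ is non-zero at the generic point of $E$.

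The ideal $\Oc_E(-\partial E)$ of the toric boundary is the subsheaf of $\Ic_0$ of functions vanishing on the other components. We have just shown that restriction to it is injective on $\Hom(\Ic_0,\omega_{X_0})$. By duality,
\[
H^n(E,\Oc_E(-\partial E))\longrightarrow H^n(X_0,\Ic_0)
\]
is surjective. The source is spanned by $e$. This follows as in Example \ref{Pn}, since every non-zero character is positive on some ray of a complete fan.

\textit{Step 3: approximation.} The complex $R\Gamma(\Xc',\Ic)$ is perfect and commutes with base change. By Step 2 and Nakayama's lemma, $e$ generates the top cohomology $H^n(\Xc',\Ic/\lambda\Ic)$ for every non-zero $\lambda\in R'$. So an integral cochain whose coboundary is divisible by $\lambda$ is congruent modulo $\lambda$ to $ae+\delta h$, with $a$ and $h$ integral.

After scaling, this is the hypothesis of Lemma \ref{newton}, for the norms defined by $\Xc'$ and any $c>1$. Since $\|F-1\|<1$ on $\rho^{-1}(b)$, we obtain \eqref{star} over $K'$ with $m=1$. Take the norm to $K$, and then the $[K':K]$-th root given by the binomial series. This solves \eqref{star} over $K$.

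(3) Shrink $V$ so that $W_V\subset T^\an$. The coordinates of $T$ restrict to units with slopes $m_1,m_2$. The residue of the invariant form of $T$ on $W_V$ is $\det(m_1,m_2)$. This is Jacobi's residue formula, an identity over $\Z$ which holds in every characteristic. So the determinant is non-zero, and $\trop=\alpha\circ\rho$ on $W_V$ for an invertible real affine map $\alpha$.

The open immersion $W_V\to\trop^{-1}(\alpha V)$ is topologically proper and has connected target, so it is an isomorphism. By Example \ref{Pn} and Lemma \ref{newton} with $c=1$, we can solve \eqref{star} on $\PP^2$ with $m=1$. Pull the solution back along $Y\to\PP^2$, which maps $D$ into the toric boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We claim that in cases (1)--(3), $\Phi(g;s)$ is a small family whenever all $|g_i|<1$. For tight fibrations this follows from \eqref{star}. If $\chr k=0$, it follows from \eqref{expformula}. If $\chr K=p>1$, then some $\Phi^{p^j}$ is a small family by Proposition \ref{conv}(1). Its coefficients are the $p^j$-th powers of those of $\Phi$, so $\Phi$ is a small family too.

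Define
\[
\res(1+g)=\Phi(g;1).
\]
By \eqref{ident}, this is a homomorphism of sheaves $\Oc^1\to K^\times$. It is the identity on constants, so it extends to a retraction $\res:K^\times\Oc^1\to K^\times$, which preserves valuations. We define $\Aff_K$ as the pushout of \eqref{units} along $\res$. By \eqref{expformula}, this is the structure of \cite{KS} when $\chr k=0$.

In the remaining cases some $\Phi^{p^j}$ is a small family. We then define $\res(1+g)$ as the $p^j$-th root, in $K^\times\otimes\Z[1/p]$, of its value at $s=1$.
\end{proof}

Putting $s=1$ in \eqref{star} gives the identity on which \S\ref{period} rests.

\begin{cor}\label{key}
Let $f\in\Oc^1(W_V)$. If $\rho$ is tight, then $\langle f\rangle=\langle\res f\rangle$ in $H^n(X^\an,\Gc^1)$. For any $\rho$, if $p>1$, then $\langle f^m\rangle=\langle a\rangle$ for some power $m$ of $p$ and some $a\in K^\times$ representing $\res(f)^m$.
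\end{cor}

\subsection{Log Calabi-Yau surfaces}

For the fibration of \S\ref{fibration}, the group $\Aff_K(O)$ is the group of monomials $az^m$ on $T$. Put $\theta_j=x_j/\mu_j$.

\begin{prop}\label{monodromy}
The monodromy of $\Aff_K$ along $\lambda_j$ is $z^m\mapsto z^m\theta_j^{\langle m,\bv_j\rangle}$.
\end{prop}

\begin{proof}
Pulling back the last statement of Example \ref{Pn} to $Y$ gives $\Phi(az^m;s)=1$ over $O$ for $m\neq0$. Hence $\res(1+\theta_j^{\pm1})=1$ wherever $|\theta_j^{\pm1}|<1$.

In the numbering along one ray, the two charts around $b_j$ are related by $y_{j-1}=\mu_j(1+\theta_j)y_j$. In $\Aff_K$ this becomes
\begin{equation}\label{transition}
y_{j-1}=\mu_jy_j\quad\text{where }|\theta_j|<1,\qquad y_{j-1}=\mu_j\theta_jy_j\quad\text{where }|\theta_j|>1 .
\end{equation}
So the monodromy fixes $x$ and multiplies $y_{j-1}$ by $\theta_j$, the direction being fixed by \eqref{ff}. Locally on $O$, the section $y_{j-1}$ is a constant times $y_0$ times a power of $x$. The formula follows.
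\end{proof}

\section{Non-archimedean periods}\label{period}

\subsection{The period map}

The \textit{non-archimedean period map} is the connecting homomorphism
\[
\Pc^\an:H_1(B,\La)=H^{n-1}_c(B,\La)\longrightarrow H^n_c(B,K^\times)=K^\times
\]
of the extension $\Aff_K$. From now on, $e$ denotes a cocycle representing the positive generator of $H^n_c(B,\Z)$.

\begin{defn}\label{liftdef}
Let $\beta$ be a tropical cycle, and let $q\in K^\times$ represent $\Pc^\an(\beta)$. A \textit{lift} of $\beta$ is an $(n-1)$-cochain $u=\tilde uh$ of $\Gc$ on $X^\an$ satisfying
\[
\delta u=q^e ,
\]
where:
\begin{enumerate}
\item $\tilde u$ is a compactly supported cochain of $\Oc^\times$ on $B$, whose slopes form a cocycle representing $\beta$, and $\delta\tilde u\equiv q^e$ modulo $\Oc^1$;
\item $h$ is a cochain of $\Gc^1$.
\end{enumerate}
\end{defn}

\begin{prop}\label{lifts}
If $\rho$ is tight, every tropical cycle has a lift. For any $\rho$, if $p>1$, some multiple $p^j\beta$ has a lift. Two lifts with the same $q$ and $e$ differ by the product of a coboundary, a compactly supported $K^\times$-valued cocycle on $B$, and a cocycle of $\Gc^1$.
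\end{prop}

\begin{proof}
Use \eqref{units} to lift a cocycle representing $\beta$ to a cochain $\tilde u$. Then $\delta\tilde u$ has values in $K^\times\Oc^1$.

The functor $H^n_c(B,-)$ is right exact and commutes with direct sums. Every sheaf on $B$ is a quotient of a sum of sheaves $\Z_V$, extended by zero from charts. Hence $H^n_c(B,K^\times\Oc^1)$ is generated by the classes of the cocycles $f^{e_V}$, where $e_V$ generates $H^n_c(V,\Z)$ and $f$ is a section over $V$. After changing $\tilde u$ by a cochain of $K^\times\Oc^1$, we may therefore write
\[
\delta\tilde u=a^e\prod_if_i^{e_{V_i}},\qquad a\in K^\times,\quad f_i\in\Oc^1(W_{V_i}).
\]
By definition, $\Pc^\an(\beta)=a\prod\res f_i$. Corollary \ref{key} now provides $h$, after raising to a power of $p$ if $\rho$ is not tight.

Given two lifts, the ratio of the cochains $\tilde u$ is a coboundary times a cochain of $K^\times\Oc^1$. Write the latter as $a'h'$, with $a'$ valued in $K^\times$ and $h'$ in $\Oc^1$. Then $\delta a'$ has values in $K^1=K^\times\cap\Oc^1$. The map $H^n_c(B,K^1)\to H^n_c(B,K^\times)$ is injective, so we can move a $K^1$-valued cochain from $a'$ to $h'$ and make $a'$ a cocycle. The remaining factor of the ratio of the two lifts is a cochain of $\Gc^1$, and it must be a cocycle.
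\end{proof}

Replacing $e$ by $e+\delta e'$ replaces $u$ by $uq^{e'}$. This will not affect any of the classes below.

\subsection{Comparison with algebraic periods}

\begin{proof}[Proof of Theorem \ref{thmB}]
(1) Take the fibration of \S\ref{fibration} and the isomorphism of Proposition \ref{corr}. Let $\beta=\sum\lambda_j\otimes a_j$ be a cycle, and lift each $a_j$ to $z^{a_j}\in\Aff_K(O)$. By Proposition \ref{monodromy}, the boundary of the lifted chain is $\prod\theta_j^{d_j}$. Since $\sum d_jm_j=0$, Lemma \ref{Dperp} gives
\[
\Pc^\an(\beta)=\prod_j\mu_j^{-d_j}=\Pc(L_d).
\]

(2) We reconstruct $U$ from $\Sk(U)$, the sheaf $\Aff_K$ and its valuation map. The monodromy around $b_j$ determines $\theta_j$ up to inversion. It therefore determines the line $Z_j$, along which $\val\theta_j=0$.

A \textit{system of cuts} is a choice, for each $j$, of one of the two halves of $Z_j$ starting at $b_j$, such that any two cuts are disjoint or nested. Their complement $O'$ is contractible. So $\Aff_K(O')$ is an extension of a lattice by $K^\times$, and it is the group of units of a torus, determined up to translation. The direction of the $j$-th cut defines a toric divisor. Blow up the point $\theta_j=-1$ on this divisor for each $j$, and remove the strict transform of the boundary. For the cuts $H_j$ the result is $U$. It remains to show that all systems of cuts give the same surface.

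By \eqref{far}, two non-parallel cuts would cross if both were opposite to the corresponding $H_j$. So the reversed cuts are all parallel. On each line, a system is determined by the interval which the cuts leave uncovered. Moving these intervals past one singular point at a time, we reduce to reversing a single cut.

Let this cut lie on $Z_j$ and have direction $\bv$. Put $\theta=\theta_j$, and let $y$ be a monomial of degree $1$ on $\bv$. By \eqref{transition}, the new torus has coordinates $(\theta,y')$, where $y'=y$ on the side $|\theta|<1$ and $y'=y/\theta$ on the side $|\theta|>1$.

Choose a toric compactification whose fan contains $\pm\bv$, so that $\theta$ is a ruling. The birational map $y'=y/(1+\theta)$ is the elementary transformation in the fibre $\theta=-1$. It blows up the point of this fibre on the divisor of $\bv$, and contracts the fibre to a point on the divisor of $-\bv$. It identifies the two boundaries and preserves $\theta$. Over $\theta=0$ and $\theta=\infty$ it is given on the boundary by the two monomial formulas above.

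By \eqref{far}, a cut which is not parallel to $\bv$ lies on the side of $Z_j$ towards which it points. So the elementary transformation matches all the other centres, and the two blown-up surfaces are isomorphic.

(3) The fibration is tight, so $\beta$ has a lift $u$, with $q=\Pc^\an(\beta)$. The extended tropicalisation of $\overline Y$ maps $(Y^\an,D^\an)$ to a closed disc and its boundary circle. It induces an isomorphism on $H^1$ between the circle and $D^\an$. By the proof of Proposition \ref{conv}(3), $\gamma_0$ is the pullback of a generator of the relative $H^2$ of the disc. Hence $e=\delta e'$ on $Y^\an$, where $e'|_D$ is a cocycle generating $H^1(D^\an,\Z)$.

The cocycle $uq^{-e'}$ defines a line bundle $L_\beta$, which is algebraic by GAGA. By Proposition \ref{lifts}, other choices change it by a class which is infinitely $\ell$-divisible in $\Pic(Y_\CC)$ for $\ell\neq p$. This group is a lattice, so $L_\beta$ is well defined, and it is additive in $\beta$.

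Since $u|_D=1$, the restriction $L_\beta|_D$ has the constant transition functions $q^{-e'}$. Thus $L_\beta\in D^\perp$ and $\Pc(L_\beta)=q^{\pm1}$. The sign depends only on the orientations of $B$ and $D$, and we orient $B$ to make it positive.
\end{proof}

\subsection{Comparison with $\ell$-adic periods}

Let $K$ be a local field, let $\ell\neq\chr K$, and let $j:U\to X$ be the inclusion. We use two results.
\begin{enumerate}
\item[(a)] For a proper morphism of varieties, higher direct images of torsion \'etale sheaves commute with analytification \cite[Theorem 3.7.2]{Hu}.
\item[(b)] The map $H^n_c(|U^\an_\CC|,\Q_\ell)\to H^n_c(U_{\overline K},\Q_\ell)$ from topological to \'etale cohomology is injective. This includes $\ell=p$ \cite[Theorem 1.1]{Be00}.
\end{enumerate}
By (b) and Lemma \ref{AM}, the \'etale class of $\gamma_0$ is not torsion. So $\Pc_\ell$ is defined.

\begin{proof}[Proof of Theorem \ref{thmC}]
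Let $N$ be a power of $\ell$. The Kummer sequences on $X$ and $D$ show that $j_!\bmu_N$ is quasi-isomorphic to $[\Gc\xrightarrow{N}\Gc]$ on the \'etale site of $X_\CC^\an$. By (a), a pair of cochains $(\alpha,u)$ of $\Gc$, of degrees $n$ and $n-1$, therefore defines a class in $H^n_c(U_{\overline K},\bmu_N)$ whenever $\delta\alpha=1$ and $\delta u=\alpha^N$.

Suppose that $\beta$ has a lift $u$. Choose a compatible system of $N$-th roots $q_N$ of $q$ in $\overline K$. The pairs $(q_N^e,u)$ define a class
\[
\kappa(u)\in H_\ell .
\]
Changing the roots changes it by an element of $\Z_\ell(1)\gamma_0$. We let $\cl_\ell(\beta)$ be its image in the quotient.

We check that this does not depend on the lift. By Proposition \ref{lifts}, there are two kinds of cocycle $u'$ for which we must show that $(1,u')$ is zero in $H_\ell$.

First let $u'$ be a $K^\times$-valued cocycle on $B$. Its class lies in the divisible group $H^{n-1}_c(B,\CC^\times)=H_1(B,\Z)\otimes\CC^\times$, so $(1,u')$ is a coboundary.

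Next let $u'$ be a cocycle of $\Gc^1$. If $\ell\neq p$, it has a unique $N$-th root in $\Gc^1$, and we are done. If $\ell=p$, then $\chr K=0$. For large $i$, the additive cocycle $\xi=p^i\log u'$ is so small that $\exp(s\xi)$ is a cocycle of $\Gc$ on $X_\CC^\an\times\mathbb D$, where $\mathbb D$ is the closed unit disc. By (a), the higher direct images of $j_!\bmu_N$ on $\mathbb D$ are constant. The classes at $s=0$ and $s=1$ therefore agree for every $N$. So the class of $(1,u')$ is killed by $p^i$, and it is zero in $H_\ell$.

A product of lifts is a lift of the sum, so $\cl_\ell$ is additive. If $\rho$ is not tight, we put $\cl_\ell(\beta)=p^{-i}\cl_\ell(p^i\beta)$ for large $i$, tensoring with $\Q$ when $\ell=p$. This is well defined, because two representatives $q$ of the same period become equal after raising to a power of $p$.

Finally, let $\sigma\in G_K$. The covering, $e$ and $u$ are defined over $K$, so $\sigma$ sends $(q_N^e,u)$ to $(\sigma(q_N)^e,u)$. Hence
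\begin{equation}\label{action}
\sigma\kappa(u)-\kappa(u)=\big(\sigma(q_N)/q_N\big)_N\cdot\gamma_0 .
\end{equation}
Thus $\cl_\ell(\beta)$ is invariant, and its image under $\Pc_\ell$ is the Kummer class of $q=\Pc^\an(\beta)$.
\end{proof}

\begin{rmk}\label{geometric}
For $\ell\neq p$, we can remove $h$ by extracting its $N$-th root. The class $\kappa(u)$ then comes from $H^n_c(W_\CC,\Z_\ell(1))$. It is the class attached to $\beta$ by the Leray spectral sequence, in which $R^i\rho_*\bmu_N^{\otimes i}=\bigwedge^i\La/N$. This is the \'etale version of the usual cycle fibred in $(n-1)$-tori over $\beta$.

For $\ell=p$, the rational cycle class can also be defined without reference to $\Pc^\an$. Suppose that the conditions of Definition \ref{liftdef} hold for some other $q'\in K^\times$. The last paragraph of the proof of Proposition \ref{lifts} then gives $\langle q/q'\rangle=1$ in $H^n(X^\an,\Gc^1)$. Taking logarithms and using Lemma \ref{nonzero}, we see that $q/q'$ is a $p$-power root of unity.
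\end{rmk}

\subsection{Flat cohomology}

Let $K$ be a local field of characteristic $p$, let $D=\emptyset$, and let $N$ run through the powers of $p$. Let $\Hc_N$ be the flat sheaf on finite $K$-algebras associated with
\[
A\longmapsto H^n_{\mathrm{fl}}(X_A,\bmu_N)=H^n_{\text{\'et}}\big(X_A,[\G_m\xrightarrow{N}\G_m]\big).
\]

\begin{lem}\label{flatlem}
These groups can be computed on $X_A^\an$. The map $\bmu_N\to\Hc_N$ given by $\zeta\mapsto(\zeta^e,1)$ is injective.
\end{lem}

\begin{proof}
By d\'evissage and coherent GAGA, the first claim reduces to the case where $N=p$ and $A$ is a field. Let $\Omega^1$ be the sheaf of absolute differentials, $Z^1$ the closed ones and $C$ the Cartier operator. On a regular $\mathbb F_p$-scheme, $\dlog$ identifies $\G_m/p$ with the kernel of $1-C:Z^1\to\Omega^1$, and this map is surjective in the \'etale topology \cite[\S2]{Sh}.

This applies to $X_A$. It also applies to the spectra of affinoid algebras \'etale over $X_A^\an$, and hence to $X_A^\an$. Since $[A:A^p]$ is finite, $\Omega^1$ and $Z^1$ are coherent, the latter through Frobenius, and both commute with analytification. The first claim follows from GAGA.

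After a finite extension of $K$, a finite algebra is a product of algebras $K\oplus\mathfrak n$ with $\mathfrak n$ nilpotent. For such an algebra, $\bmu_N(A)\subseteq1+\mathfrak n$, and $1+\mathfrak n\otimes\Oc_X$ is a direct factor of $\G_m$ on $X_A$. Injectivity now follows from Lemma \ref{AM}.
\end{proof}

Let $\overline H_p$ be $\varprojlim_N(\Hc_N/\bmu_N)(K)$ modulo torsion. The connecting maps define $\Pc_p:\overline H_p\to\varprojlim K^\times/(K^\times)^N$, since the target is torsion free.

\begin{thm}\label{flat}
If $\rho$ comes from a Calabi-Yau model, there is a canonical map $\cl_p:H_1(B,\La)\to\overline H_p$ with $\Pc_p\circ\cl_p=\Pc^\an$. For arbitrary $\rho$, the same holds after tensoring with $\Q$.
\end{thm}

\begin{proof}
Let $u$ be a lift of $\beta$. By Lemma \ref{flatlem}, the rule $q_N\mapsto(q_N^e,u)$ is an equivariant embedding of the $\bmu_N$-torsor of $N$-th roots of $q$ into $\Hc_N$. Its image is a section of $\Hc_N/\bmu_N$ over $K$, whose connecting class is $q$. These sections are compatible as $N$ varies.

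It remains to check independence of the lift. A $K^\times$-valued cocycle on $B$ becomes an $N$-th power in cohomology over a finite extension, so it gives zero in $\Hc_N$. For a cocycle $u'$ of $\Gc^1$, recall that $H^{n-1}(X,\Ic)=0$. The iteration of Lemma \ref{newton}, run without parameters and with $i=n-1$ and $e=0$, shows that a $p$-power of $u'$ is a coboundary. So $u'$ gives a torsion class. We finish as in the proof of Theorem \ref{thmC}.
\end{proof}

\subsection{K3 surfaces}

\begin{proof}[Proof of Corollary \ref{corK3}]
Put $H=H^2(X_{\overline K},\Q_\ell(1))$ and $H_0=\Q_\ell(1)\gamma_0$. The group $G_K$ preserves the intersection form. It acts on $H_0$ by the cyclotomic character and fixes each $\kappa(u)$ modulo $H_0$. So $H_0$ is isotropic and orthogonal to every $\kappa(u)$. Hence $\cl_\ell$ takes values in $H_0^\perp/H_0$, which has dimension $20$.

The isomorphism $\bigwedge^2\La\cong\Z$ defines a symmetric form $\beta\cdot\beta'$ on $H^1_c(B,\La_\Q)$. By Poincar\'e duality, its radical is the kernel of the map to $H^1(B,\La_\Q)$, which is spanned by the invariant loops. By Lemma \ref{fill}, the quotient by the radical is $H_1(S^2,\iota_*\La)\otimes\Q$. It is also $H^1(S^2,\iota_*\La_\Q)$, which has dimension at least $20$ because
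\[
\chi(S^2,\iota_*\La_\Q)=2(2-24)+24=-20 .
\]
To obtain the isomorphism, it is therefore enough to show that $\kappa(u)\cup\kappa(u')$ is a fixed non-zero multiple of $\beta\cdot\beta'$, for lifts $u,u'$ of $\beta,\beta'$.

For $\ell\neq p$, this follows from Remark \ref{geometric}. The Leray spectral sequence is multiplicative, and $H^4_c(W_\CC,\Q_\ell)\to H^4(X_\CC,\Q_\ell)$ is an isomorphism, as the trace identifies both with $\Q_\ell(-2)$ \cite[\S7.2]{Be93}.

For $\ell=p$, we use the multiplicative Hodge--Tate spectral sequence $H^a(X_\CC,\Omega^b)(-b)\Rightarrow H^{a+b}(X_\CC,\Q_p)\otimes\CC$. It degenerates, and the identification of its $b=1$ row sends the Kummer class of a unit $f$ to $\dlog f$ \cite[Theorem 3.20, Proposition 3.23, Lemma 3.24]{Sch}. It therefore sends $\kappa(u)\cup\kappa(u')$, up to sign, to
\[
\dlog u\cup\dlog u'\in H^2(X_\CC,\Omega^2).
\]
Sections of $\Oc^1$ have logarithms. So this \v Cech cocycle differs from $(\beta\cup\beta')\,\Omega/\Res\Omega$ by a cocycle with values in $d\Omega^1$. Since cohomology vanishes above degree $2$, the group $H^2(X^\an,d\Omega^1)$ is a quotient of $H^2(X,\Omega^1)=0$. The product is thus $(\beta\cdot\beta')\langle\Omega\rangle/\Res\Omega$, and $\langle\Omega\rangle\neq0$ by Lemma \ref{nonzero}. This proves the isomorphism.

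By \eqref{action}, the map $\Pc^\an$ now determines the action of $G_K$ on $H_0^\perp$. The form $\beta\cdot\beta'$ determines the intersection form there, up to a scalar. An isometry of $H$ which is the identity on $H_0^\perp$ is the identity. Hence these data determine the representation $H$.
\end{proof}

\end{document}
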